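# The Zaks–Perles–Wills volume conjecture for simplices, and for all lattice polytopes of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ and $k\ge1$, we prove that the Zaks–Perles–Wills simplex is the unique lattice $d$-simplex of maximal volume with $k$ interior lattice points. If $d$ exceeds an absolute constant, we prove that it is the unique maximizer among all lattice $d$-polytopes with $k$ interior lattice points.

## 1. Introduction

Let $s_1=2$, $s_{i+1}=s_1\cdots s_i+1$ be the Sylvester sequence, and put $u_i=s_i-1$. Thus $u_1,u_2,\ldots=1,2,6,42,1806,\ldots$, and
$$u_{i+1}=u_is_i=s_1\cdots s_i,\qquad \sum_{l\le i}\frac1{s_l}=1-\frac1{u_{i+1}}.$$
In dimension $m$ we write $\operatorname{Vol}=m!\operatorname{vol}$, and $\cong$ denotes affine unimodular equivalence. Let $\mathcal P^d(k)$ be the family of lattice $d$-polytopes with exactly $k\ge1$ interior lattice points. Zaks, Perles and Wills [ZPW] found the simplex
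$$S_{d,k}=\operatorname{conv}\bigl(0,s_1e_1,\dots,s_{d-1}e_{d-1},(k+1)u_de_d\bigr)\in\mathcal P^d(k),\qquad \operatorname{Vol}S_{d,k}=(k+1)u_d^2 .$$
It is conjectured to maximize the volume in $\mathcal P^d(k)$ for $d\ge3$, uniquely unless $(d,k)=(3,1)$; see [BK, Conjecture 1.5].

**Previous results.** Improving on [H, LZ, P], Averkov, Krümpelmann and Nill [AKN20] obtained the best general bounds:
$$\operatorname{Vol}S\le(d+1)\,k\,u_d^2\ \text{ for simplices},\qquad \operatorname{vol}P\le\bigl(d(2d+1)u_{2d+1}\bigr)^dk\ \text{ for polytopes}.$$
The conjectured bound was known in the following cases:

- simplices with $k=1$ [AKN15];
- simplices having a facet with exactly one relative interior lattice point [A20];
- reflexive polytopes [BKN];
- dimension three, by [K] for $k=1$, by [BK] for $k=2$, and by the recent preprint of Liu, Tang, Tao and Zhang [LTTZ] for $k\ge3$.

**New results.**

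**Theorem A.** *Let $d\ge4$ and $k\ge1$. Every simplex $S\in\mathcal P^d(k)$ satisfies $\operatorname{Vol}S\le(k+1)u_d^2$, with equality if and only if $S\cong S_{d,k}$.*

**Theorem B.** *There is an absolute constant $d_0$ such that, for all $d\ge d_0$ and $k\ge1$, every $P\in\mathcal P^d(k)$ satisfies $\operatorname{Vol}P\le(k+1)u_d^2$, with equality if and only if $P\cong S_{d,k}$.*

**Theorem C.** *For all $d,k\ge1$, every $P\in\mathcal P^d(k)$ satisfies $\operatorname{vol}P\le((d+1)u_{d+1})^dk$.*

Theorem A is the sharp form of the main theorem of [AKN20]. Theorem C removes the doubling of the dimension from their polytope bound, a problem posed in that paper. The constant $d_0$ is effective, but we have not computed it. We do not settle the conjecture for non-simplices with $4\le d<d_0$.

**Sources of ideas.** Jumps between lattice points and box counting come from [H, LZ, P], and product-sum inequalities from [A12, AKN20]. Lemma 1 is a variant of Soundararajan's argument [S]. Combining projections with flatness goes back to [KL, NZ]. The new idea for Theorem A is that a failure of the product-sum inequalities creates enough additional interior points to compensate for it. For Theorem B, we show that the successive projections of an extremal polytope are Sylvester simplices.

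## 2. Three tools

**Lemma 1.** *Let $\alpha_1\ge\dots\ge\alpha_m\ge0$ and $a_1,\dots,a_m>0$, and put $\Delta_t=\sum_{i\le t}(a_i-\alpha_i)$.*

*(a) Suppose that $\eta\ge0$, $\theta_t>0$, and for all $t$*
$$\theta_t\prod_{i\le t}\alpha_i+\sum_{i\le t}\alpha_i\le\theta_t\prod_{i\le t}a_i+\sum_{i\le t}a_i+\eta .$$
*Then $\Delta_t\ge-\eta$ for all $t$.*

*(b) If $\alpha_m>0$ and all $\Delta_t\ge0$, then $\sum_i\log(a_i/\alpha_i)\le\Delta_m/\alpha_m$, with equality only if $a_i=\alpha_i$ for all $i$.*

*Proof.* Both parts use $\log(a_i/\alpha_i)\le(a_i-\alpha_i)/\alpha_i$ and Abel summation against the nondecreasing sequence $1/\alpha_i$. This gives (b) directly.

For (a), let $t$ be the first index with $\Delta_t<-\eta$. Then $\sum_{i=l}^t(a_i-\alpha_i)<0$ for every $l\le t$. Hence $\alpha_t>0$ and $\sum_{i\le t}(a_i-\alpha_i)/\alpha_i<0$. So $\prod_{i\le t}a_i<\prod_{i\le t}\alpha_i$, contradicting the hypothesis. ∎

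Let $\alpha_1,\dots,\alpha_t>0$ with $\sigma=1-\sum\alpha_i>0$. A *jump* for $\alpha$ is a tuple of integers $(N;m_1,\dots,m_t)$ with
$$N\ge2,\qquad \sum m_i=N-1,\qquad N\alpha_i-m_i>0\ \text{ for all } i.$$
Since $\sum(N\alpha_i-m_i)=1-N\sigma<1$, all $m_i$ are nonnegative. If the $v_i$ and $x=\sum\alpha_iv_i+\sigma w$ are lattice points, the jump produces the lattice point
$$Nx-\sum m_iv_i=\sum(N\alpha_i-m_i)v_i+N\sigma w. \tag{1}$$
The jump *covers* $z\in\mathbb R^t$ if $z_i\le N\alpha_i-m_i$ for all $i$. Let $Z(\alpha)$ be the set of points of $\prod(0,\alpha_i]$ covered by no jump.

**Lemma 2.** $0<\operatorname{vol}Z(\alpha)\le\sigma$.

*Proof.* Points with $\sum z_i>1-2\sigma$ are not covered, so the volume is positive.

The vectors $M\alpha-m$, with $m\in\mathbb Z^t$ and $M=\sum m_i$, form a lattice of determinant $\sigma$. If $\operatorname{vol}Z(\alpha)>\sigma$, there are distinct $z,z'\in Z(\alpha)$ with $z-z'=M\alpha-m$ and $M\ge0$. As $|z_i-z_i'|<1$, we have $M\ne0$. Then $(M+1)\alpha-m=\alpha+z-z'\ge z$, so $z$ is covered, a contradiction. ∎

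Let $T_m=\operatorname{conv}(0,s_1e_1,\dots,s_me_m)$, so that $\operatorname{Vol}T_m=u_{m+1}$. Its only interior lattice point is $\mathbf 1=(1,\dots,1)$, with barycentric coordinates $1/u_{m+1},1/s_1,\dots,1/s_m$. For affine $f$,
$$(m+1)!\int_{T_m}f=u_{m+1}\sum_{v\text{ vertex of }T_m}f(v). \tag{2}$$
A *chord* of a polytope will always mean its intersection with a line parallel to the last coordinate axis.

**Lemma 3.** *(a) An affine function taking integer values at $\mathbf 1$ and at the vertices of $T_m$ takes integer values on $\mathbb Z^m$.*

*(b) Let $d\ge3$, $P\in\mathcal P^d(k)$ and $\operatorname{Vol}P\ge(k+1)u_d^2$. If deleting the last coordinate maps $P$ onto $T_{d-1}$, then $P\cong S_{d,k}$.*

*Proof.* (a) The linear coefficients lie in $s_i^{-1}\mathbb Z$ and have an integer sum. Since the $s_i$ are pairwise coprime, each coefficient is an integer.

(b) Let $A,B$ be affine functions whose graphs support $P$ at the lower and upper ends of the chord over $\mathbf 1$. Then $f=B-A\ge0$ on $T_{d-1}$, and $f(\mathbf 1)\le k+1$. Since $s_i<u_d$ for $i<d$, (2) gives
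$$\operatorname{Vol}P\le u_d\sum_vf(v)\le u_d^2f(\mathbf 1)\le(k+1)u_d^2 .$$
So equality holds throughout. Thus $P$ is the whole region between the two graphs, $f(s_ie_i)=0$ for all $i$, and $f(\mathbf 1)=k+1$. In particular $A$ is integral at the vertices of $T_{d-1}$. It is also integral at $\mathbf 1$, since otherwise the chord would contain $k+1$ interior lattice points. By (a), subtracting $A$ from the last coordinate is unimodular, and it maps $P$ onto $S_{d,k}$. ∎

## 3. Simplices: proof of Theorem A

Let $S\in\mathcal P^d(k)$ be a simplex with $d\ge4$. Put $n=d-1$ and $V=\operatorname{Vol}S$. We write points in barycentric coordinates. Lattice vectors then form a lattice $\Lambda\subset\{y\in\mathbb R^{d+1}:\sum y_i=0\}$.

Deleting any one coordinate identifies $\Lambda$ with a lattice of determinant $1/V$ in $\mathbb R^d$. A measurable set $X\subset\mathbb R^d$ therefore contains on average $V\operatorname{vol}X$ points of a translate of $\Lambda$. We also use that a finite nonempty set $A\subset\mathbb R^d$ satisfies $|A-A|\ge2|A|-1$, with equality only for arithmetic progressions.

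For an interior lattice point $x=(\beta_1,\dots,\beta_{d+1})$, put
$$\pi_t=\beta_1\cdots\beta_t,\qquad \sigma_t=\sum_{i>t}\beta_i,\qquad \Phi=\pi_n\sigma_n,\qquad \operatorname{Box}(x)=\prod_{i\le d}(0,\beta_i].$$

### 3.1. A counting inequality

Let $k^+$ be the number of interior lattice points $q$ with $q_{d+1}\ge2\beta_{d+1}$, and let $E$ be the union of their boxes $\operatorname{Box}(q)$.

**Lemma 4.** *For every $x$ and every numbering of the vertices,*
$$k+1\ge V\bigl(\Phi+\operatorname{vol}(E\setminus\operatorname{Box}(x))\bigr).$$

*Proof.* Let $K_j=\{y\in\Lambda:|y_i|<\beta_i\text{ for all }i\ne j\}$ and $K=K_d\cap K_{d+1}$. Let $\nu(\cdot)$ count pairs $\pm y$ of nonzero vectors. Each pair in $K_d$ gives at least one interior point $x\pm y$, and each pair in $K$ gives two. None of these points is counted by $k^+$. Hence
$$k\ge k^++1+\nu(K)+\nu(K_d). \tag{3}$$
For each of the following three sets $X$, choose at least $V\operatorname{vol}X$ points of $X$ in one translate of $\Lambda$.

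First let $X=\prod_{i\ne d}(0,\beta_i]$. All differences lie in $K_d$, so
$$\nu(K_d)+1\ge V\pi_n\beta_{d+1}. \tag{4}$$

Next let $X=E$. Let $z^*$ be a chosen point with the largest coordinate sum, and let $q$ be a point counted by $k^+$ with $z^*\in\operatorname{Box}(q)$. For each chosen $z$, the lattice point $q+(z-z^*)$ has $i$th coordinate at least $z_i>0$ for $i\le d$, and last coordinate at least $q_{d+1}$. So $k^+\ge V\operatorname{vol}E$.

Finally let $X=\operatorname{Box}(x)\setminus E$. Let $y=z-z'$ be a difference of chosen points with $y_{d+1}\ge0$. Then $x+y$ is an interior lattice point whose box contains $z$. Since $z\notin E$, we have $y_{d+1}<\beta_{d+1}$. So all differences lie in $K$, and $\nu(K)+1\ge V\operatorname{vol}(\operatorname{Box}(x)\setminus E)$.

Insert the three bounds in (3) and use $\Phi=\pi_d+\pi_n\beta_{d+1}$. ∎

### 3.2. A good interior point

From now on, number the vertices so that $\beta_1\ge\dots\ge\beta_{d+1}$.

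**Lemma 5.** *Let $1=\tau_0>\dots>\tau_n>0$ with $\tau_n\le\tau_{n-1}/7$, and put $b_t=\tau_{t-1}-\tau_t$. If $\sigma_t\ge\tau_t$ for all $t\le n$, then $\Phi\ge\tau_nb_1\cdots b_n$, with equality only if $\beta_t=b_t$ for all $t\le n$.*

*Proof.* If $\sigma_n\le\beta_n$, add Lemma 1(b), with $m=n$, to the inequality $\log(\tau_n/\sigma_n)\le-(\sigma_n-\tau_n)/\sigma_n$.

Otherwise $\beta_n<\sigma_n\le2\beta_n$. Then $\beta_n\sigma_n\ge\frac29\sigma_{n-1}^2$ and $\beta_{n-1}\ge\sigma_{n-1}/3$, while $b_n\tau_n\le\frac6{49}\tau_{n-1}^2$. Put $\xi=\tau_{n-1}/\sigma_{n-1}$. Lemma 1(b), with $m=n-1$, gives
$$\frac{\tau_nb_1\cdots b_n}{\Phi}\le\frac{27}{49}\,\xi^2e^{3(1-\xi)}\le\frac{12e}{49}<1.\qquad∎$$

**Lemma 6.** *Some interior lattice point satisfies $u_d^2\Phi>3/4$.*

*Proof.* As in [P, AKN20], choose $x$ maximizing $\beta_{d+1}$. Put $g=\sigma_n/2$, so that $\beta_{d+1}\le g\le\beta_n$ and $g\le1/(d+1)$. By (1) and maximality, no jump for $(\beta_1,\dots,\beta_t)$ covers a point of $\prod_{i\le t}(g,\beta_i]$. Lemma 2 gives
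$$\prod_{i\le t}(\beta_i-g)\le\sigma_t\qquad(t\le n). \tag{5}$$

*Case 1: $g\le1/(2u_d)$.* Put $\tau_0=1$, $\tau_t=\tau_{t-1}(\tau_{t-1}-g)/(1+\tau_{t-1})$ and $p_t=u_{t+1}\tau_t$. Then
$$p_t=p_{t-1}(p_{t-1}-gu_t)\frac{u_t+1}{u_t+p_{t-1}}.$$
The numbers $R_m=\sum_{i\le m}(2^{m-i+1}-1)u_i$ satisfy $R_3=19$ and $R_{m+1}\le3R_m+u_{m+1}$. Hence $R_m<u_{m+1}/2$ for $m\ge3$, and so $gR_n<1/4$.

If $3/4<p_{t-1}\le1$, the recursion gives $0\le1-p_t\le2(1-p_{t-1})+gu_t$. By induction,
$$0\le1-p_t\le g\sum_{i\le t}2^{t-i}u_i,\qquad \sum_{t\le n}(1-p_t)\le gR_n<\tfrac14 .$$
For $b_t=\tau_{t-1}-\tau_t$ we have $b_t-g=\tau_t/\tau_{t-1}\in(0,1/s_t]$ and $b_t\ge p_{t-1}/s_t$. In particular $\prod_{i\le t}(b_i-g)=\tau_t$. By (5), Lemma 1(a) applies to $\beta_i-g$ and $b_i-g$, and gives $\sigma_t\ge\tau_t$. Lemma 5 now gives $u_d^2\Phi\ge p_1\cdots p_n>3/4$.

*Case 2: $g>1/(2u_d)$.* We use the test functions of [AKN20]. Put $g_l=1/((d+1)u_l)$ for $l\le n$, and $g_d=1/(2u_d)$. Choose $l\le n$ with $g_{l+1}\le g\le g_l$, and define
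$$b_i=\frac1{s_i}+g\quad(i<l),\qquad b_l=\frac1{u_l}-dg,\qquad b_i=g\quad(l<i\le n).$$
Then $\sum_{i\le t}\beta_i\le\sum_{i\le t}b_i$ for $t\le n$, with equality for $t=n$. For $t<l$ this follows from (5) and Lemma 1(a), applied to $\beta_i-g$ and $1/s_i$. For $t\ge l$ it says that $\sigma_t\ge(d+1-t)g$. By Lemma 1(b),
$$\Phi\ge f_l(g):=2g^{d-l}\Bigl(\frac1{u_l}-dg\Bigr)\prod_{i<l}\Bigl(\frac1{s_i}+g\Bigr).$$
The function $f_l$ is log-concave on $[g_{l+1},g_l]$, and $f_l(g_{l+1})=f_{l+1}(g_{l+1})$ for $l<n$. So it suffices to bound $f_n(g_d)$ and the values $f_l(g_l)$. We have
$$u_d^2f_n(g_d)\ge\frac{s_n-d/2}{u_n}\ge\frac56,\qquad f_l(g_l)\ge\frac2{Y_l},\quad\text{where } Y_l=(d+1)^{d-l+1}u_l^{d-l+2}.$$

For $d=4$ we have $Y_1=625$, $Y_2=2000$ and $f_3(g_3)=352/810000$. So all three values $f_l(g_l)$ exceed $\frac34u_4^{-2}=1/2352$.

For $d\ge5$ we have $Y_l\le u_d^2$, by induction on $d$. For $d=5$ the values are $6^5$, $6^4\cdot2^5$, $6^7$ and $6^2\cdot42^3$, all below $1806^2$. Passing from $d$ to $d+1$ multiplies each old $Y_l$ by at most $e(d+2)u_{d-1}\le s_d^2$. The new value $(d+2)^2u_d^3$ is at most $u_d^4\le u_{d+1}^2$. ∎

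### 3.3. The sharp bound

Assume $V\ge(k+1)u_d^2$, and take $x$ from Lemma 6. For $1\le t\le n$, put
$$Z_t=Z(\beta_1,\dots,\beta_t),\qquad \theta_t=\operatorname{vol}(Z_t)/\pi_t>0.$$
Let $Z_0$ be a point and $\theta_0=1$. A jump extends by $m_t=0$, so $Z_t\subseteq Z_{t-1}\times(0,\beta_t]$. The complement $W_t$ of $Z_t$ in this product has volume $D_t\pi_t$, where $D_t=\theta_{t-1}-\theta_t\ge0$.

*The gain in the count.* Every point of $W_t$ is covered by a jump with $m_t\ge1$. For such a jump $N>1/\beta_t>t$. By (1),
$$E\supseteq W_t\times\prod_{t<i\le d}(0,(t+1)\beta_i].$$
These sets are disjoint for different $t$. Since $\pi_d\ge\Phi/2$, Lemma 4 yields
$$1\ge\frac{(k+1)u_d^2}{V}\ge u_d^2\Phi\,(1+G),\quad\text{where } G=\sum_{t\le n}w_tD_t,\quad w_t=\frac{(t+1)^{d-t}-1}2. \tag{6}$$
By Lemma 6, $G<1/3$.

*The loss in $\Phi$.* Put $\kappa_t=\theta_t/\theta_{t-1}$, $\tau_0=1$ and $\tau_t=\kappa_t\tau_{t-1}^2/(1+\kappa_t\tau_{t-1})$. With $b_t=\tau_{t-1}-\tau_t$ we have $\tau_t=\theta_tb_1\cdots b_t$. Lemma 2 gives $\theta_t\pi_t\le\sigma_t$, so $\sigma_t\ge\tau_t$ by Lemma 1(a).

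The numbers $p_t=u_{t+1}\tau_t$ satisfy
$$p_t=\kappa_tp_{t-1}^2\frac{u_t+1}{u_t+\kappa_tp_{t-1}},\qquad\text{so}\qquad \kappa_tp_{t-1}^2\le p_t\le1 .$$
In particular $\tau_n/\tau_{n-1}\le1/s_n\le1/7$, and Lemma 5 gives $u_d^2\Phi\ge p_n^2/\theta_n$.

Write $1/\kappa_1=1+\rho$, so that $\rho=D_1/\theta_1$. Then $p_1=2/(2+\rho)$ and
$$p_2\ge\kappa_2\frac{3p_1^2}{2+p_1}=\frac{\kappa_2}{(1+\rho/2)(1+\rho/3)}\ge\kappa_2e^{-5\rho/6}.$$
Put $H=2^{d-2}\ge4$. Iterating $p_t\ge\kappa_tp_{t-1}^2$, and using $\log\kappa_1\le-D_1$ and $\log(1/\kappa_t)\le D_t/\theta_t$, we get
$$-\log(u_d^2\Phi)\le\Bigl(\frac{5H}{6\theta_1}-1\Bigr)D_1+\sum_{t=2}^n\frac{2^{d-t}-1}{\theta_t}D_t .$$
Because $G<1/3$, the coefficient of each $D_t$ is at most $\frac67w_t$:

- For $t=1$ we have $w_1=H-\frac12$ and $\theta_1\ge1-1/(3w_1)$. So $H/\theta_1\le H+\frac12$, and the coefficient is at most $\frac56w_1$.
- For $t=2$ we have $w_1,w_2\ge\frac72$, so $\theta_2\ge\frac{19}{21}$. Also $2^{d-2}-1\le\frac34w_2$, and $\frac34\cdot\frac{21}{19}<\frac67$.
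- For $t\ge3$ we use that all $w_i\ge\frac32$, so $\theta_t\ge\frac79$. Also $2^{d-t}-1\le\frac23w_t$.

With (6), this gives $\log(1+G)\le\frac67G$. Since $0\le G<\frac13$ and $\log\frac43>\frac27$, concavity forces $G=0$.

Hence all $\theta_t=1$, $b_t=1/s_t$ and $u_d^2\Phi\ge1$. By (6) and the equality statement of Lemma 5,
$$V=(k+1)u_d^2,\qquad V\Phi=k+1,\qquad \beta_i=1/s_i\quad(i\le n).$$
This proves the inequality in Theorem A.

### 3.4. Equality

For $k=1$ and $d\ge4$, uniqueness of the maximizer is [AKN15, Theorem 2.2(b)]. So let $k\ge2$, and put $\mu=V\pi_d\ge(k+1)/2>1$.

Each pair in $K_{d+1}\setminus K$ gives a point counted by $k^+$. Thus (3) and (4) give $\nu(K_{d+1})\le k-V\pi_n\beta_{d+1}=\mu-1$.

Let $A$ be the intersection of $\operatorname{Box}(x)$ with a translate of $\Lambda$. Then
$$2|A|-1\le|A-A|\le|K_{d+1}|\le2\mu-1,$$
and the mean of $|A|$ is $\mu$. So equality holds for almost every translate. It follows that $\mu\ge2$ is an integer, that $K_{d+1}=\{jy:j\in\mathbb Z,\ |j|<\mu\}$ for some $y$, and that almost every $A$ is a $\mu$-term progression with difference $y$. Averaging $|A\cap(A+y)|$ gives
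$$\prod_{i\le d}\bigl(1-|y_i|/\beta_i\bigr)=1-1/\mu .$$
Since $\mu y\notin K_{d+1}$, some $i\le d$ has $|y_i|\ge\beta_i/\mu$. So, up to sign, $y=(\beta_i/\mu)(e_{d+1}-e_i)$.

If $i\le n$, then $\beta_i/\sigma_n\ge u_n\ge6$. Lemma 4, applied to $x+y$ with the same numbering, gives
$$k+1\ge V\Phi\,(1-1/\mu)(1+6/\mu)>k+1,$$
which is absurd. So $i=d$, and the edge joining the last two vertices has lattice length at least $\mu/\beta_d=V/u_d$.

The projection of $S$ along this edge is therefore a lattice $n$-simplex of normalized volume at most $u_d$. It contains a lattice point with barycentric coordinates $1/s_1,\dots,1/s_n,1/u_d$. By Lemma 3(a) it is an integral affine image of $T_n$. Comparing volumes shows that this map is unimodular. Lemma 3(b) now gives $S\cong S_{d,k}$. ∎

## 4. Deep lattice points: proof of Theorem C

Let $Q\subset\mathbb R^m$ be a lattice polytope with an interior lattice point, and fix any point $c\in\operatorname{int}Q$. The *depth* of $z\in Q$ is
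$$\max\{\delta\in[0,1]:z\in\delta c+(1-\delta)Q\}=\min_h\frac{h(z)}{h(c)},$$
where $h\ge0$ runs over the facet inequalities of $Q$. Depth is a concave function of $z$.

**Lemma 7.** *Let $x$ be a lattice point of maximal depth $\delta$.*

*(a) We have $\delta\ge1/u_{m+1}$.*

*(b) If $m$ is sufficiently large and $\delta\le e^{m^2}/u_{m+1}$, then $x$ is a convex combination $\delta c+\sum_{i=1}^m\alpha_iv_i$, where the $v_i$ are affinely independent vertices of a facet and $|\alpha_i-1/s_i|\le e^{-m/20}$.*

*Proof.* We may assume $0<\delta<1$. Carathéodory's theorem gives a representation $x=\delta c+\sum\alpha_iv_i$ with such $v_i$ and with $\alpha_1\ge\dots\ge\alpha_m\ge0$. Put $\pi_t=\alpha_1\cdots\alpha_t$ and $\sigma_t=1-\sum_{i\le t}\alpha_i$. By (1), a jump for $(\alpha_1,\dots,\alpha_t)$ would give a lattice point of depth at least $2\delta$. So Lemma 2 gives $\pi_t\le\sigma_t$ for all $t$.

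Fix $0\le l\le m$ with $\pi_l>0$. Define $U_{l+1}=1/\pi_l$, $U_{i+1}=U_i(U_i+1)$ and $a_i=1/(U_i+1)$. Then
$$\pi_l\prod_{l<i\le t}a_i=\frac1{U_{t+1}}=\pi_l-\sum_{l<i\le t}a_i .$$
Apply Lemma 1(a) to the indices $i>l$, with $\theta_t=\pi_l$ and $\eta=\sigma_l-\pi_l$. It gives $\delta=\sigma_m\ge1/U_{m+1}$. For $l=0$ this is (a).

For (b), put $L_l=\log(\pi_lu_{l+1})=\log(u_{l+1}/U_{l+1})$. For $U\ge1$, the derivative of $\log(U^2+U)$ with respect to $\log U$ is at least $3/2$. Since $\log(u_{m+1}/U_{m+1})\le m^2$, it follows that $L_l\le(2/3)^{m-l}m^2$.

Now use $(\sqrt\alpha-\sqrt a)^2\le a-\alpha+\alpha\log(\alpha/a)$ and Abel summation, with $\alpha_{m+1}=0$:
$$\sum_i\bigl(\sqrt{\alpha_i}-s_i^{-1/2}\bigr)^2\le\delta+\sum_{l:\,\alpha_l>0}(\alpha_l-\alpha_{l+1})L_l\le\delta+m^2\bigl((2/3)^{m/2}+\alpha_{\lceil m/2\rceil}\bigr).$$
Both $\delta$ and $\alpha_{\lceil m/2\rceil}$ are doubly exponentially small in $m$, the latter because $\alpha_l^l\le\pi_l\le e^{m^2}/u_{l+1}$. Hence $|\alpha_i-1/s_i|=O(m(2/3)^{m/4})$, which proves (b). ∎

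If $c$ is the centroid of a $d$-polytope $P$, then classically $c-\frac1d(P-c)\subseteq P$. So every nonnegative concave function $f$ on $P$ satisfies
$$\max_Pf\le(d+1)f(c). \tag{7}$$

*Proof of Theorem C.* Put $\lambda=1/((d+1)u_{d+1})$. By Lemma 7(a) and (7), some lattice point $x$ satisfies $h(x)\ge\lambda\max_Ph$ for every facet inequality $h\ge0$. Thus $x+\lambda(z-z')\in\operatorname{int}P$ for all $z,z'\in\operatorname{int}P$. Some translate of $\lambda\operatorname{int}P$ contains at least $\lambda^d\operatorname{vol}P$ lattice points. Hence $k\ge\lambda^d\operatorname{vol}P$. ∎

## 5. Polytopes: proof of Theorem B

Let $d$ be large, and let $P\in\mathcal P^d(k)$ satisfy $\operatorname{Vol}P\ge(k+1)u_d^2$. We must show that $P\cong S_{d,k}$. All implied constants are absolute, and $o(1)$ refers to $d\to\infty$, uniformly in $k$ and $P$.

### 5.1. The tower of projections

Let $c$ be the centroid of $P$. Given affine lattice coordinates $z_1,\dots,z_d$, we use the following notation:

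- $P_i$ is the projection of $P$ to the first $i$ coordinates, and $V_i=\operatorname{Vol}P_i$.
- $\delta_i$ is the maximal depth of a lattice point of $P_i$, with respect to the image of $c$.
- $C_i$ is the fibre of $P\to P_i$ through $c$, and $\omega_i$ is its width in the coordinate $z_{i+1}$.

We set $V_0=\delta_0=1$. The coordinates are *reduced from $j$* if $\omega_i$ is the lattice width of $C_i$ for all $j\le i<d$. This can be arranged without changing $z_1,\dots,z_j$, by choosing $z_{j+1},z_{j+2},\dots$ successively.

We need five facts.

**(F1)** Every chord of $P_{i+1}$ has length at most $(d+1)\omega_i$, by (7). Hence $V_{i+1}\le d(d+1)\omega_iV_i$. Likewise, (7) and the Brunn–Minkowski inequality give $V_d\le d^{O(d)}V_i\operatorname{vol}C_i$.

**(F2)** The fibre of $P$ over a point of $P_i$ of depth $\delta$ contains a translate of $\delta C_i$, by convexity.

**(F3)** A primitive integral facet inequality $h\ge0$ of $P_i$ satisfies $h\le V_i$ on $P_i$, as one sees from pyramids over the facet. Hence every interior lattice point of $P_i$ has depth at least $1/V_i$.

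**(F4)** Consider a chord of $P_{i+1}$ over an interior lattice point of $P_i$. Each end lies on a facet contained in the graph of an affine function $A$. A lattice $i$-simplex in this facet projects to a simplex of normalized volume $N\le V_i$, and $NA$ is integral on $\mathbb Z^i$.

**(F5)** There is an absolute constant $a$ such that every convex body $C\subset\mathbb R^m$, $m\le d$, of lattice width at least $d^a$ has at least $\frac12\operatorname{vol}C$ interior lattice points.

Fact (F5) is standard; compare [FL]. By the flatness theorem [KL], a convex body without interior lattice points has lattice width $O(m^2)$. So $\lambda\operatorname{int}C+\mathbb Z^m=\mathbb R^m$ for $\lambda=1/(2d)$. Some translate $t+(1-\lambda)C$ contains at least $\frac12\operatorname{vol}C$ lattice points. We may take $t\in\lambda\operatorname{int}C$, and then this translate lies in $\operatorname{int}C$.

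**Lemma 8.** *There is an absolute constant $b$ such that the following holds with $\eta_i=d^{b(i+1)}/u_{i+1}$. Let $0\le j\le d-2$. Suppose that $P_j\subseteq T_j$ (no condition if $j=0$) and that the coordinates are reduced from $j$.*

*(a) For $j\le i\le d-1$, we have $V_i\le d^{b(i+1)}u_{i+1}$ and $\delta_i\le\eta_i$.*

*(b) For $j\le i\le d-2$, every chord of $P_{i+1}$ over an interior lattice point of $P_i$ has length at most $1+\eta_i$. Each lattice point on it is within $\eta_i$ of an end.*

*Proof.* We claim that $\delta_i\omega_i<d^a$ for $j\le i\le d-2$. Whenever this inequality holds, (F1) and Lemma 7(a) give, for an absolute constant $a'\ge3$,
$$V_{i+1}\le d^{a'}V_i/\delta_i\le d^{a'}u_{i+1}V_i. \tag{8}$$
Suppose the claim first fails at $i$. Then $V_i\le d^{O(i)}u_{i+1}$ by (8). Facts (F2) and (F5) give $k\ge\frac12\delta_i^{d-i}\operatorname{vol}C_i$. By (F1) and Lemma 7(a),
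$$V_d\le d^{O(d)}k\,u_{i+1}^{d-i+1}\le d^{O(d)}k\,u_d^{3/2},$$
where we used $u_d\ge u_{i+1}^{2^{d-i-1}}$ and $d-i\ge2$. This contradicts $V_d\ge(k+1)u_d^2$. So the claim holds, and (8) gives the bound on $V_i$ in (a).

By (F2), $\delta_{d-1}\omega_{d-1}\le k+1$. Hence
$$u_d^2\le V_d/(k+1)\le d^{a'}V_{d-1}/\delta_{d-1}. \tag{9}$$
Since $1/\delta_i\le V_i$ by (F3), downward induction using (9) and (8) gives $V_i\ge d^{-a'}u_{i+1}$ for $j\le i\le d-1$. Solving (8) and (9) for $\delta_i$ now gives $\delta_i\le d^{O(i+1)}/u_{i+1}$.

For (b), let the chord have length $\ell$, and let a lattice point on it have distance $\varepsilon$ from the nearer end. The chord contains a point at least as deep as its image in $P_i$, so of depth at least $1/V_i$. By concavity of depth,
$$\varepsilon/\ell\le\eta':=V_i\delta_{i+1}\le d^{O(i+1)}/u_{i+1}.$$
If $\ell>1$, some lattice point has $\varepsilon\ge(\ell-1)/2$. So if $\eta'\le1/4$, then $\ell\le1+4\eta'$, and every lattice point has $\varepsilon\le2\eta'$. If $\eta'>1/4$, then $u_{i+1}\le d^{O(i+1)}$, and
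$$\ell\le(d+1)\omega_i\le d^{O(1)}u_{i+1}\le d^{O(i+1)}/u_{i+1}.$$
In both cases (b) holds for a large enough absolute constant $b$. ∎

### 5.2. The bottom of the tower

Put $r=\lfloor\frac12\log_2d\rfloor$. Since $\log u_i=\Theta(2^i)$,
$$u_{r+1}=e^{O(\sqrt d)},\qquad d^{O(i^2)}=u_i^{o(1)}\ \text{ uniformly for } i\ge r-2. \tag{10}$$

**Lemma 9.** *In suitable lattice coordinates, $P_{r-2}\subseteq T_{r-2}$.*

*Proof.* Take coordinates reduced from $0$. By Lemma 8(a), Lemma 7(b) applies to $Q=P_{d-1}$. We obtain an interior lattice point $x=\delta c+\sum\alpha_iv_i$ of $Q$ with $|\alpha_i-1/s_i|\le e^{-(d-1)/20}$; here $c$ also denotes its image in $Q$. Define the lattice point
$$v_0=u_{r+1}\Bigl(x-\sum_{i=1}^rv_i/s_i\Bigr).$$
Bars will denote projection to the first $r$ coordinates.

*Step 1: $\bar v_0\in P_r$.* Let $h\ge0$ be a primitive integral facet inequality of $P_r$. By (F3), Lemma 8(a) and (10),
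$$h(\bar v_0)\ge-r\,u_{r+1}V_r\,e^{-(d-1)/20}>-1.$$
Since $h(\bar v_0)$ is an integer, it is nonnegative.

*Step 2: $\bar v_0,\dots,\bar v_r$ are affinely independent.* For $1\le l\le r$, put
$$w_l=u_l\Bigl(x-\sum_{1\le i<l}v_i/s_i\Bigr)-v_l .$$
These lattice vectors are triangular combinations of the independent vectors $x-v_1,\dots,x-v_r$, so they are independent. Moreover $x\pm w_l/(2u_l)\in Q$. Indeed, the coefficient of $v_i$ in this point is $\alpha_i\pm\frac12(\alpha_i-1/s_i)\ge0$ for $i<l$, and $\alpha_l\pm\frac12(\alpha_l-1/u_l)\ge0$ for $i=l$. The other coefficients of $x$ are multiplied by $1\pm\frac12$.

By Lemma 8(b), for each $1\le i\le d-1$ there is an affine function, nonnegative on $P_i$, whose value at $x$ is at most $\eta_{i-1}$ and whose linear part $h_i$ is $\pm z_i$ plus a combination of $z_1,\dots,z_{i-1}$. Therefore
$$|h_i(w_l)|\le2d^{bi}u_l/u_i .$$
The integer matrix $(z_i(w_l))_{i,l}$ has rank $r$. Let $i_1<\dots<i_r$ index the rows that are not in the span of earlier rows. The corresponding minor is a nonzero integer. Up to sign, it equals the same minor of $(h_i(w_l))$. Hence
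$$1\le r!\,2^r\prod_{l\le r}\frac{d^{bi_l}u_l}{u_{i_l}}\le d^{O(i_r^2)}\frac{u_r}{u_{i_r}}.$$
If $i_r>r$, then $u_r\le u_{i_r}^{1/2}$, which contradicts (10). So $i_l=l$ for all $l$. Thus the $\bar w_l$ are independent, which proves Step 2.

*Step 3: $\Sigma=\operatorname{conv}(\bar v_0,\dots,\bar v_r)\cong T_r$.* Put $M=d^{b(r+1)}$, so that $\delta_r\le M/u_{r+1}$. Let $y_0,\dots,y_r$ be the barycentric coordinates of $\Sigma$.

Consider the affine map $\phi$ with $\phi(0)=\bar v_0$ and $\phi(s_ie_i)=\bar v_i$. It sends $\mathbf 1$ to $\bar x$, so it is integral by Lemma 3(a). Its index is $N=\operatorname{Vol}\Sigma/u_{r+1}\le M$. On $P_r$ we have $|y_i|\le V_r/\operatorname{Vol}\Sigma\le M$. So every affine function $h\ge0$ on $P_r$ with $h(\bar c)=1$ satisfies
$$\sum_{i=0}^rh(\bar v_i)\ge1/M. \tag{11}$$
If $N>1$, the lattice $\phi^{-1}(\mathbb Z^r)\subseteq N^{-1}\mathbb Z^r$ has a point in $(0,1]^r$ other than $\mathbf 1$. Its image has all $y_i\ge1/(Ns_r)$, so by (11) it has depth at least $1/(M^2s_r)$. Since $M^3<u_r$, this contradicts $\delta_r\le M/u_{r+1}$. So $N=1$.

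*Step 4.* Change the first $r$ coordinates so that $\phi$ is the identity. Fix $0\le i\le r$. Put $q=\mathbf 1-e_i$ if $i\ge1$, and $q=\mathbf 1$ if $i=0$. This lattice point of $T_r$ has $y_l(q)\ge1/s_r$ for all $l\ne i$.

Its depth is at most $M/u_{r+1}$. So there is an affine $h\ge0$ on $P_r$ with $h(\bar c)=1$ and $\sum_{l\ne i}h(\bar v_l)\le M/u_r$. By (11), $h(\bar v_i)\ge1/(2M)$. Since $h=\sum_lh(\bar v_l)y_l$, we get
$$y_i\ge-2M^3/u_r\quad\text{on }P_r.$$
By (10), the integral affine functions $z_i=s_iy_i$ for $1\le i\le r-2$, and
$$u_{r-1}\Bigl(1-\sum_{i\le r-2}z_i/s_i\Bigr)=u_{r-1}(y_0+y_{r-1}+y_r),$$
are therefore greater than $-1$ on $P_r$. Hence they are nonnegative at its vertices. These are the facet inequalities of $T_{r-2}$. ∎

### 5.3. An exact slicing inequality

The next lemma is a standard consequence of Brunn's theorem. Low-dimensional cases are also used in [LTTZ].

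**Lemma 10.** *Let $F\subset\mathbb R^m$ be an $m$-polytope whose first coordinate ranges over an interval of length $\ell$. Let $F'$ be its section at distance $\varepsilon\in(0,\ell/2]$ from an end. Then*
$$\operatorname{Vol}F\le\ell\,(\ell/\varepsilon)^{m-1}\operatorname{Vol}F'.$$
*Equality holds for pyramids with apex at an end at distance $\varepsilon$ from $F'$ and base at the other end. For $m\ge3$ it holds only for these.*

*Proof.* For $m=1$ this is an identity. For $m\ge2$, the $(m-1)$st root of the section volume is concave. So it is bounded by a nonnegative affine function $f$ that agrees with it at $F'$. The integral $\int f^{m-1}$ is convex in the slope of $f$, strictly so if $m\ge3$. It is therefore largest when $f$ vanishes at a nearer end, which gives the bound. If equality holds and $m\ge3$, a pyramid over the far section, with apex in the near section, has the same volume as $F$ and so equals $F$. ∎

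Fix an interior lattice point $x$ of $P$. For $0\le i<d$, let $\ell_i$ be the length of the chord of $P_{i+1}$ through $(x_1,\dots,x_{i+1})$. Let $\varepsilon_i$ be the distance from this point to the nearer end. By (F4), $\varepsilon_i\ge1/V_i$. Define
$$\Gamma_0=\hat V_0=1,\qquad \Gamma_{i+1}=\Gamma_i\ell_i/\varepsilon_i,\qquad \hat V_{i+1}=\hat V_i\Gamma_i\ell_i .$$
Let $F_i^m$ be the fibre of $P_m$ over $(x_1,\dots,x_i)$. Repeated use of Lemma 10 gives
$$V_m\le\hat V_i\,\Gamma_i^{m-i}\operatorname{Vol}F_i^m\le\hat V_m\qquad(0\le i\le m\le d). \tag{12}$$
In particular $\varepsilon_i\ge1/\hat V_i$, so
$$\Gamma_i\le\hat V_i,\qquad \hat V_{i+1}\le\ell_i\hat V_i^2. \tag{13}$$

Put $X_i=\hat V_i\Gamma_i/u_{i+1}^2$. We claim that
$$X_{d-1}\ge1,\qquad\text{and}\qquad X_{d-1}=1\ \Longrightarrow\ V_{d-1}=\hat V_{d-1}. \tag{14}$$
Since $\ell_{d-1}\le k+1$, we have $(k+1)u_d^2\le V_d\le\hat V_d\le(k+1)u_d^2X_{d-1}$. This gives the inequality. If $X_{d-1}=1$, then $V_d=\hat V_d$, so $F_0^d,\dots,F_{d-3}^d$ are pyramids as in Lemma 10. So are their projections $F_i^{d-1}$. Hence (12) is an equality for $m=d-1$.

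### 5.4. Climbing the tower

Let $j\le d-1$ be maximal such that $P_j\subseteq T_j$ in some lattice coordinates. Use such coordinates, reduced from $j$, and put $U=u_{j+1}$. By Lemma 9, $j\ge r-2$, so $U\to\infty$ as $d\to\infty$.

We have $(x_1,\dots,x_j)=\mathbf 1$. For $i<j$ we have $\ell_i\le1+1/u_{i+1}$ and $\varepsilon_i\ge1/V_i\ge1/u_{i+1}$. Hence
$$\Gamma_j\le U,\qquad \hat V_j\le U, \tag{15}$$
with equality in both if $P_j=T_j$.

If $j=d-1$, then (14) and (15) give $V_{d-1}=\hat V_{d-1}=u_d$. So $P_{d-1}=T_{d-1}$, and Lemma 3(b) gives $P\cong S_{d,k}$.

Suppose now that $j\le d-2$. We derive a contradiction. Put $\lambda_i=1+u_{i+1}^{-0.9}$. By Lemma 8(b) and (10), $\ell_i\le\lambda_i$ for $j\le i\le d-2$. For these $i$,
$$X_{i+1}=\frac{\hat V_i\Gamma_i^2\ell_i^2}{\varepsilon_iu_{i+2}^2}\le\lambda_i^2X_i^2\,\frac{V_i}{\hat V_i}. \tag{16}$$
Downward induction from (14) gives
$$X_i\ge\lambda_i^{-2}\quad(j\le i\le d-1),\qquad V_i/\hat V_i\ge\lambda_i^{-4}X_i^{-2}\quad(j\le i\le d-2). \tag{17}$$
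Let $I$ be the chord of $P_{j+1}$ over $\mathbf 1$.

**Step 1: $I$ has only one interior lattice point.** Suppose not. Identify $I$ with $[0,\ell]$, where $\ell=1+o(1)$. Its two interior lattice points lie near opposite ends, at distances between $1/U$ and $o(1)$ from them. Orient $I$ so that $x$ lies over the one near $0$.

Let $f(t)$ be the length of the chord of $F_j^{j+2}$ over $t\in I$. At both lattice points $f\le L$, where $L=k+1$ if $j=d-2$, and $L=1+o(1)$ otherwise, by Lemma 8(b). Since $f$ is concave and nonnegative,
$$f(t)\le LU\bigl(\min(t,\ell-t)+2/U\bigr).$$
Thus $\operatorname{Vol}F_j^{j+2}=2\int f\le(\frac12+o(1))LU$. By (12) and (15),
$$V_{j+2}\le(\tfrac12+o(1))LU^4 .$$
There are three cases.

*Case $j=d-2$.* The last bound contradicts $V_d\ge(k+1)u_d^2\ge(k+1)U^4$.

*Case $j\le d-4$.* By (13), both $\Gamma_{j+2}$ and $\hat V_{j+2}$ are at most $(1+o(1))U^4$. Also $1/\varepsilon_{j+2}\le V_{j+2}$ and $u_{j+4}\ge U^8$. The identity in (16) gives $X_{j+3}\le\frac12+o(1)$, contradicting (17).

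*Case $j=d-3$.* Let $g(t)$ be the greatest length of a chord of $P$ lying over $t\in I$. This is a concave function of $t$. At the lattice point under $x$, concavity of chord length gives
$$g\le(k+1)\ell_{j+1}/\varepsilon_{j+1}\le(1+o(1))(k+1)U^2.$$
Hence $g(t)\le(1+o(1))(k+1)U^3(t+2/U)$ on $I$. Since $\int_0^1t\min(t,1-t)\,dt=\frac18$,
$$\operatorname{Vol}F_j^d\le6\int fg\le(\tfrac34+o(1))(k+1)U^4 .$$
By (12) and (15), $V_d\le(\frac34+o(1))(k+1)U^8$. This is impossible, as $u_d^2\ge U^8$.

**Step 2: this lattice point has distances $1/U$ and $1$ from the ends of $I$.** By Step 1 and (F4), both distances are fractions in $(0,1]$ with denominators at most $U$. By (15), (16) and (17),
$$1-2U^{-1.8}\le X_{j+1}\le\frac{U\ell_j^2}{\varepsilon_j(U+1)^2}.$$
If $\varepsilon_j\ne1/U$, then $\varepsilon_j\ge1/(U-1)$, so $\ell_j^2/\varepsilon_j\le(1+\varepsilon_j)^2/\varepsilon_j\le U^2/(U-1)$. If $\varepsilon_j=1/U$ and the other distance is less than $1$, then $\ell_j\le1$. In either case $X_{j+1}\le1-1/U+O(U^{-2})$, a contradiction.

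**Step 3: $P_{j+1}\subseteq T_{j+1}$ in suitable coordinates.** Reflect $z_{j+1}$ if necessary, so that the nearer end of $I$ is the upper one. Let $A$ and $B$ be affine functions given by (F4) at the lower and upper ends.

The value $B(\mathbf 1)$ has denominator $U$. So the projected simplex in (F4) has normalized volume $U$, and it is all of $T_j$. Thus $P_j=T_j$, and $B$ is integral at the vertices of $T_j$.

Put $y_0=1-\sum_{i\le j}z_i/s_i$. By Lemma 3(a), the function $B-(U+1)y_0$ is integral. After a unimodular shear we may therefore assume that $B=(U+1)y_0$. Then $A(\mathbf 1)=0$.

Equality in (15), together with Step 2, gives $\hat V_{j+1}=\Gamma_{j+1}=u_{j+2}$ and $X_{j+1}=1$. By (14) if $j=d-2$, and by (17) otherwise,
$$V_{j+1}\ge(1-4U^{-1.8})u_{j+2}=u_{j+2}-O(U^{0.2}). \tag{18}$$
Put $\zeta_i=-A(s_ie_i)$. These numbers are nonnegative because $A\le B$ on $T_j$. From $A(\mathbf 1)=0$ we get $A(0)=U\sum\zeta_i/s_i$. Applying (2) to $B-A$ gives
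$$V_{j+1}\le u_{j+2}-U\sum_{i\le j}\zeta_i\,(U/s_i-1).$$
If some $\zeta_i\ne0$, then $\zeta_i\ge1/U$ by (F4). Moreover $U/s_i-1\ge u_j-1\ge\frac12U^{1/2}$. This contradicts (18).

So $A=0$, and
$$P_{j+1}\subseteq\{z\in T_j\times\mathbb R:0\le z_{j+1}\le s_{j+1}y_0\}=T_{j+1}.$$
This contradicts the maximality of $j$ and completes the proof of Theorem B. ∎
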